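\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\delta_{\mathrm{TV}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Prv}{\mathcal{P}}
\newcommand{\Noise}{\mathsf{N}}
\newcommand{\Tn}{\mathsf{T}}
\newcommand{\Lift}{\mathsf{L}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\NC}{\mathsf{NC}}
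\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Ppoly}{\mathsf{P}/\mathsf{poly}}

\title{Optimal Verification of Distribution Properties Needs Computational Soundness:
Unconditional Lower Bounds for Interactive Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An untrusted analyst can convince us that a distribution has a property at a much lower cost than we would pay to find out ourselves. Herman and Rothblum showed that, if collision-resistant hash functions exist, every efficiently decidable property of distributions over $[N]$ can be verified to accuracy $\eps$ with roughly $\sqrt{N}/\eps^2$ samples and bits of communication. Their protocol is sound against polynomial-time provers. Can the same cost be achieved against all provers, with no assumptions?

We prove that it cannot. For every $\eta>0$ we give an explicit property, the distance to which is computable exactly in $\NC$, such that at a small constant accuracy every statistically sound interactive proof for it uses $N^{3/4-\eta}$ samples or bits of communication. If the verifier is held to the near-optimal $\widetilde{O}(\sqrt{N}/\eps^2)$ samples, then the communication must be $\widetilde{\Omega}(N^{1-\eta})$. In that regime, the protocol in which the prover sends the entire distribution is essentially optimal.

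The lower bound uses no complexity assumption. It holds for private coins, any number of rounds, and computationally unbounded parties. It separates proofs from arguments for distribution properties, and it shows that the conclusion of the Herman--Rothblum theorem itself implies $\NP\not\subseteq\Ppoly$. The main tool is a general theorem that turns a prover who succeeds on noisy codewords into one who succeeds on uniformly random strings.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Suppose that an analyst reports a conclusion about a large population, and that we can afford only a few samples of our own. Proof systems for distribution properties, introduced by Chiesa and Gur \cite{CG18}, address this situation. A verifier draws samples from an unknown distribution $D$ over $[N]$ and interacts with an untrusted prover. If $D$ has the claimed property, the prover should be able to make the verifier accept. If $D$ is $\eps$-far from the property in total variation distance, the verifier should reject.

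The number of samples needed for general properties is understood. The prover can send a description of $D$, which the verifier checks with an identity tester using $O(\sqrt N/\eps^2)$ samples, and this many samples are necessary even for uniformity \cite{CG18}. The description, however, has length $\widetilde\Theta(N)$. A central goal of later work has been to bring the communication down to the level of the sample complexity.

Herman and Rothblum reached this goal in two settings (we take $\eps$ to be constant for now). For \emph{label-invariant} properties they gave statistically sound proofs with $\widetilde O(\sqrt N)$ samples and communication \cite{HR22,HR23}. For \emph{all} properties whose distance can be approximated in polynomial time, they obtained essentially the same cost with an \emph{argument system} \cite{HR25a}: soundness holds against efficient provers, assuming collision-resistant hashing. Their statistically sound protocol for general properties is far more expensive, and uses $\widetilde O(N^{0.99})$ samples and bits for properties in uniform $\NC$ \cite{HR24}. This leaves a basic question. Is cryptography only a convenient way to reach $\sqrt N$, or does it make possible something that is otherwise impossible?

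\subsection{Our Results: A Lower Bound for an Efficiently Decidable Property}
\label{sec:results}

We show unconditionally that statistically sound proofs cannot match argument systems, even for a property that is very easy to decide from a full description of the distribution.

\begin{theorem}[Main result: a sample--communication tradeoff for statistically sound proofs]
\label{thm:main}
For every $\eta\in(0,1/4)$ there are a constant $\eps_0>0$ and an explicit distribution property $\Pi=(\Pi_N)_N$ as follows.
\begin{itemize}
\item Easy to decide: given the list of probabilities of a distribution $D$ over $[N]$, the distance $\TV(D,\Pi_N)$ can be computed exactly in polynomial time, and in fact in uniform $\NC$.
\item Hard to verify: for all sufficiently large $N$ and all $\eps\in(0,\eps_0]$, every interactive proof for $\Pi_N$ with proximity parameter $\eps$, whose verifier draws $s$ samples with $1\le s\le N^{1-\eta}/\eps$, has communication complexity
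\[
c\;>\;N^{1-\eta}\cdot\min\left\{1,\ \frac{\sqrt N/\eps^2}{s}\right\}.
\]
\end{itemize}
\end{theorem}

The theorem places no other restriction on the protocol. The number of rounds is arbitrary, the verifier's messages may depend on its samples and on secret coins, both parties may be computationally unbounded, and the honest prover may know $D$ exactly. Completeness is required only for distributions that have the property, so the bound also holds for tolerant verification.

\paragraph{On the complexities.}
Two points on the tradeoff are of particular interest.
\begin{enumerate}
\item \emph{Near-optimal sample complexity.} If $s=\widetilde O(\sqrt N/\eps^2)$ and $\eps\ge N^{-1/2+2\eta}$, then $c=\widetilde\Omega(N^{1-\eta})$. Since $\eta$ is arbitrary, no general statistically sound protocol with this many samples saves a polynomial factor in communication over sending the whole distribution. The exponent here is tight.
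\item \emph{Total cost.} For every $\eps\le\eps_0$ we have $\max\{s,c\}>N^{3/4-\eta}$. This is also a lower bound on the verifier's running time.
\end{enumerate}

\paragraph{Comparison to known lower bounds.}
The $\Omega(\sqrt N/\eps^2)$ sample bound of \cite{CG18} applies equally to proofs and to arguments. Chiesa and Gur also proved that for \emph{public-coin} protocols the product $s\cdot c$ is at least on the order of the sample complexity of testing the property without a prover, and that this fails for private coins. For constant $\eps$, neither bound forces $\max\{s,c\}$ above $\sqrt N$. We know of no published bound that does so for general interactive proofs of an efficiently decidable property.

\subsection{Extensions and Applications}
\label{sec:applications}

\paragraph{Arguments are stronger than proofs.}
The main theorem of \cite{HR25a} states that, assuming collision-resistant hashing, every property whose distance can be approximated in polynomial time has a 4-message argument with $\widetilde O(\sqrt N/\eps^2)\cdot\poly(\kappa)$ samples, communication and verifier time. Here $\kappa$ is the security parameter, which we can take to be a small power of $N$. Applying it to $\Pi$ gives a separation in which only the upper bound is conditional.

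\begin{corollary}
\label{cor:separation}
Assume that collision-resistant hash families exist. At proximity $\eps_0$, the property $\Pi$ has a 4-message argument with $N^{1/2+\eta}$ samples and communication, while every interactive proof for it needs more than $N^{3/4-\eta}$ samples or bits of communication.
\end{corollary}

Thus the $\widetilde O(\sqrt N)$ proofs for label-invariant properties do not extend to $\NC$ properties, and the exponent $0.99$ in \cite{HR24} cannot be reduced below $3/4$.

\paragraph{Some hardness assumption is necessary.}
One might hope to keep computational soundness and only drop the assumption. Doing so would prove a circuit lower bound for $\NP$.

\begin{corollary}
\label{cor:np}
Suppose that at proximity $\eps_0$ the property $\Pi$ has a constant-round argument with a polynomial-time verifier and at most $N^{3/4-\eta}$ samples and bits of communication, which is sound against provers of size $\poly(N)$. Then $\NP\not\subseteq\Ppoly$.
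\end{corollary}

\paragraph{What we do not prove.}
We give no protocol matching the exponent $3/4$, and we do not show that efficient arguments imply one-way functions. The property depends on $\eta$, and $\eps_0=2^{-\Theta(1/\eta)}$.

\subsection{A Transfer Theorem for Noisy Provers}
\label{sec:intro-transfer}

Theorem \ref{thm:main} rests on a statement about interactive proofs for strings, which may be useful elsewhere. Consider a linear code $\{Gz\}\subseteq\F_2^n$ with a sparse and expanding generator matrix $G$. A verifier has query access to a random codeword $Gz$, and the prover knows only a copy of $z$ in which each bit was flipped with probability $\theta$. We show that if this prover convinces the verifier, then some prover convinces it on a \emph{uniformly random string}, with nearly the same probability. Up to logarithmic factors and factors that depend on the quality of $G$, this holds for up to $\theta n$ bits of communication and up to $n$ queries. The formal statement is Theorem \ref{thm:transfer}.

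The product of the communication and the number of queries may therefore be far larger than $n$. Some noise is needed for this, because a prover who knows the string exactly can prove proximity to any language in uniform $\NC$ with $n^{1/2+o(1)}$ queries and communication \cite{RVW13}.

\subsection{Further Related Work}
\label{sec:related}

Herman \cite{Her24} gave public-coin proofs for label-invariant properties at cost $\widetilde O(N^{2/3})$. Herman and Rothblum \cite{HR25b} proved lower bounds on a different resource, the sample complexity of the honest prover. Other recent work changes the model or the task, by allowing conditional samples \cite{BBCS25}, verifying farness \cite{CPSTY26}, or requiring differential privacy \cite{DDTZ26}. For proofs of proximity for strings, Kalai and Rothblum \cite{KR15} showed under a cryptographic assumption that some language in $\mathsf P$ requires cost about $\sqrt n$.

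Our proof borrows from several areas. The formula for the cheating prover is a form of pseudo-calibration \cite{BHKKMP16}, and Lemma \ref{lem:squares} is the equivalence-class argument of Grigoriev \cite{Gri01} and Schoenebeck \cite{Sch08}. Those works need nonnegativity against squares of low-degree polynomials. We need approximate nonnegativity against \emph{all} bounded nonnegative functions, and closing this gap is our main technical contribution. The general principle that bounded independence becomes more powerful after adding noise appears, for other classes of tests, in \cite{HLV18,HKKLMT26}. We also use the sequence form of strategies \cite{KMvS96}, an entropy argument in the style of \cite{IMR14}, the complex noise operator (see \cite{EI20} for other uses on the cube), Ingham's cutoff functions \cite{Ing34}, and a second-moment calculation as in \cite{Pan08}. The hard property uses a multivariate version of the syndrome matrix from algebraic decoding \cite{Pet60}.

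\section{Technical Overview of Our Lower Bound}
\label{sec:overview}

\paragraph{Background.}
Associate with a string $x$ the distribution $D_x$ of \emph{noisy labeled examples}: a random position, together with a label that is biased towards the symbol of $x$ in that position. Our property contains $D_x$ when $x$ is a codeword, and is far from $D_x$ when $x$ is random. Few positions of a random codeword are uniformly distributed, so the verifier cannot tell these cases apart alone. We must show that a short conversation does not help. In this overview $\eps$ is constant and we ignore factors of $N^{\eta}$, so that the length $n$ of the string is about $N$.

A natural attack is to choose a random codeword and imitate the honest prover for it. This fails once $s\cdot c\gg N$. For example, the verifier can split the positions into $c$ blocks and ask for the majority value in each. True answers have correlation about $\sqrt{c/N}$ with the string, and $s$ samples suffice to notice if this correlation is missing. So the cheating prover must report the statistical fluctuations of the real string correctly, while lying about its algebraic structure. We have to construct such a prover without knowing what the messages mean.

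\subsection{Adding Noise that the Verifier Cannot See}

Corrupt a random $\theta$ fraction of the codeword, and compensate by increasing the bias of all labels by a factor of about $1+\theta$. A single sample has the same distribution as before. The change is visible only through pairs of samples, and it goes unnoticed if $\theta\ll\sqrt N/s$. Completeness therefore implies that a prover who knows only a \emph{noisy copy} of the input can convince the verifier. We apply the noise to the message $z$, so that the corrupted string is again a codeword. Since $G$ is sparse, this changes few positions. The transfer theorem then gives $c\gtrsim\theta N\approx N^{3/2}/s$.

\subsection{Cheating with Negative Probabilities}

For a partial transcript $v$, let $\Omega_v(z)$ be the probability that the noisy prover sends its part of $v$ when the verifier's input is $Gz$. Every parity of $x=Gz$ is a parity of $z$. We define a function $S_v(x)$ on \emph{all} strings by copying, for each short parity of $x$, the corresponding Fourier coefficient of $\Omega_v$.

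This map is linear, so the numbers $S_v(x)$ satisfy the linear constraints that define a prover strategy. It also preserves correlations with functions of few coordinates, so on a random string this ``strategy'' is accepted with exactly the original probability. The only defect is that some of the $S_v(x)$ are negative. We show that a signed strategy can be replaced by a real one, at a loss bounded by its negative mass \emph{at the leaves} of the protocol tree. This is why the number of rounds plays no role.

\subsection{Bounding the Negative Mass}

Fix a leaf, and let $f$ indicate the strings $x$ on which its weight $S(x)$ is negative. We want to show that $\E[fS]$ is not much below zero. Since $S$ has low degree, we can replace $f$ by a low-degree truncation $p$. The expectation is then essentially $\E_z[h(z)\Omega(z)]$, where $h(z)=p(Gz)$.

Expansion implies that $\E[h\varphi^2]\ge0$ for all low-degree $\varphi$. An entropy argument shows that $\sqrt\Omega$ is close in $L_2$ to a polynomial $\varphi$ of degree about $c/\theta$. These facts are not enough, because $p$ is unbounded and can be exponentially large on the sparse set of codewords. A small approximation error could then have a huge effect.

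Two steps resolve this. First, we choose the truncation so that multiplication by $p$ has norm $O(\log n)$ on polynomials of nearly linear degree (Lemma \ref{lem:truncation}). Second, we use a self-bounding argument (Proposition \ref{prop:positivity}). Reweight $\Omega$ by a smoothed version of $h^2$. The square root of the reweighted function is \emph{also} close to a low-degree polynomial, so by the first step it cannot put most of its mass where the weight is large. It follows that the reweighting did not increase the total mass by much, which is the second-moment bound we need.

\section{Preliminaries}
\label{sec:prelims}

Logarithms are in base $2$ unless written $\ln$. We write $y_+=\max\{y,0\}$ and $y_-=\max\{-y,0\}$.

\subsection{Interactive Proofs for Distribution Properties}

A distribution property is a sequence $\Pi=(\Pi_N)_N$, where $\Pi_N$ is a set of distributions over $[N]$. We let $\TV(D,D')=\frac12\sum_u|D(u)-D'(u)|$ and $\TV(D,\Pi_N)=\inf_{D'\in\Pi_N}\TV(D,D')$.

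\begin{definition}[Interactive proof \cite{CG18}]
An interactive proof for $\Pi_N$ with proximity parameter $\eps$, sample complexity $s$ and communication complexity $c$ is a randomized verifier that draws at most $s$ independent samples from $D$ and exchanges at most $c$ bits with a prover, such that:
\begin{itemize}
\item \textbf{Completeness:} if $D\in\Pi_N$, some prover strategy is accepted with probability at least $2/3$.
\item \textbf{Soundness:} if $\TV(D,\Pi_N)\ge\eps$, every prover strategy is accepted with probability at most $1/3$.
\end{itemize}
Strategies may depend on $D$. In an \emph{argument}, soundness is required only against each polynomial-size family of provers, for all large enough $N$.
\end{definition}

We also use \emph{$Q$-query verifiers}. These have oracle access to a string $x\in\F_2^n$ in place of samples, and read at most $Q$ positions, which are determined by their private coins.

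\subsection{Protocol Trees and Signed Strategies}

As usual, the transcript so far determines who sends the next bit. We append the verifier's verdict as a final bit, so the transcripts form a binary tree with at most $2^{c+1}$ leaves. Fix the verifier's input. For a node $v$, let $R_v$ be the probability that the verifier sends its bits of $v$ when it receives the prover's bits of $v$. Then $R_v=R_{v0}+R_{v1}$ if the verifier speaks at $v$, and $R_v=R_{v0}=R_{v1}$ if the prover does.

\begin{definition}[Signed strategy]
A signed strategy assigns a real number $S_v$ to each node, such that $S_{\mathrm{root}}=1$, $S_v=S_{v0}+S_{v1}$ at prover nodes, and $S_v=S_{v0}=S_{v1}$ at verifier nodes.
\end{definition}

An actual prover gives a signed strategy with values in $[0,1]$: let $S_v$ be the probability that it sends its bits of $v$ when it receives the verifier's. The interaction then reaches leaf $\ell$ with probability $S_\ell R_\ell$.

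Let $U_\ell=R_\ell$ at accepting leaves and $U_\ell=0$ at rejecting ones. Let $U_v=U_{v0}+U_{v1}$ at verifier nodes and $U_v=\max\{U_{v0},U_{v1}\}$ at prover nodes. Then $U_{\mathrm{root}}$ is the largest acceptance probability of any prover. We denote it by $\val$, or by $\val(x)$ for a query verifier with input $x$.

\begin{lemma}[Rounding a signed strategy]
\label{lem:rounding}
For every signed strategy $S$,
\[
\val\ \ge\ \sum_{\ell\text{ accepting}}S_\ell R_\ell\ -\ \sum_{\ell}(S_\ell)_-R_\ell .
\]
\end{lemma}

\begin{proof}
We choose numbers $A_v\in[U_v,R_v]$ from the root down, starting with $A_{\mathrm{root}}=\val$. At a prover node, both children get the value $A_v$. At a verifier node we have $U_{v0}+U_{v1}\le A_v\le R_{v0}+R_{v1}$, so we can split $A_v=A_{v0}+A_{v1}$ within the required intervals. By induction from the leaves, $S_vA_v=\sum_{\ell\text{ below }v}S_\ell A_\ell$. Hence
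$\val=\sum_\ell S_\ell U_\ell+\sum_\ell S_\ell(A_\ell-U_\ell)$, and the lemma follows from $0\le A_\ell-U_\ell\le R_\ell$.
\end{proof}

\subsection{Fourier Analysis and Expanding Generators}

Expectations over $\F_2^n$ are uniform, and $\|f\|=(\E|f|^2)^{1/2}$. We identify sets with their indicator vectors, so $T+T'$ is the symmetric difference. We write $f=\sum_T\hat f(T)\chi_T$, where $\chi_T(x)=(-1)^{\sum_{j\in T}x_j}$. The degree of $f$ is the largest $|T|$ with $\hat f(T)\neq0$, and $f^{\le E}$ is the part of $f$ of degree at most $E$.

For complex $\rho$, let $\Tn_\rho f=\sum_T\rho^{|T|}\hat f(T)\chi_T$. For $t\in(0,1/2)$, let $\Noise_t=\Tn_{1-2t}$. Thus $\Noise_tf(z)=\E_ef(z+e)$, where the bits of $e$ are independent and each equals $1$ with probability $t$.

\begin{definition}[Expanding generator]
For $G\in\F_2^{n\times m}$ and $T\subseteq[n]$, let $\partial T\subseteq[m]$ be the sum of the rows indexed by $T$, so that $\chi_T(Gz)=\chi_{\partial T}(z)$. For positive integers $w$ and $k\le n$, the matrix $G$ is \emph{$(w,k)$-expanding} if every row has at most $w$ ones, and $|\partial T|\ge|T|/w$ whenever $|T|\le k$.
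\end{definition}

In particular $\partial T\ne\emptyset$ for $0<|T|\le k$, and $\partial$ is injective on sets of size at most $k/2$.

\section{Transferring a Noisy Prover to Random Strings}
\label{sec:transfer}

\begin{theorem}[Transfer theorem]
\label{thm:transfer}
There is an absolute constant $C$ such that the following holds for $n\ge C$. Let $G\in\F_2^{n\times m}$ be $(w,k)$-expanding, let $\theta\in(0,1/4]$, and let $\V$ be a $Q$-query verifier with communication complexity $c$, where
\begin{equation}
\label{eq:hyp}
\frac{w(c+\log n)}{\theta}+w^2Q\ \le\ \frac{k^2}{Cn\log^4n}.
\end{equation}
Let $(\Prv_y)_{y\in\F_2^m}$ be any prover strategies. Draw $y$ uniformly, and obtain $z$ by flipping each bit of $y$ independently with probability $\theta$. Then
\[
\E_{x\in\F_2^n}\big[\val(x)\big]\ \ge\ \Pr\big[\V\text{ with input }Gz\text{ accepts }\Prv_y\big]-\frac1{10}.
\]
\end{theorem}

The next three subsections prove the analytic facts we need, and Section \ref{sec:transfer-proof} combines them.

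\subsection{Truncating a Bounded Function}

\begin{lemma}[Truncation]
\label{lem:truncation}
There is an absolute constant $K_0\ge1$ such that the following holds with $K=K_0\log n$. Let $n\ge4$, $E\ge1$ and $\Delta$ be integers with $120\sqrt{nE}\log n\le\Delta\le n$. For every $f:\F_2^n\to[-1,1]$ there is $p:\F_2^n\to\R$ such that:
\begin{enumerate}
\item $p$ has degree at most $2\Delta$, and depends only on coordinates on which $f$ depends;
\item $\hat p(T)=\hat f(T)$ for all $|T|\le\Delta$;
\item $\|p\varphi\|\le K\|\varphi\|$ for every $\varphi$ of degree at most $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=2\sqrt{nE}$, so $4\le\lambda\le 2n$.

\paragraph{Complex noise.}
We first show that for real $u$ and $\varphi$ of degree at most $E$,
\begin{equation}
\label{eq:complex}
\|(\Tn_{e^{iu}}f)\cdot\varphi\|\le e^{\lambda|u|}\|\varphi\|.
\end{equation}
Put $\rho=e^{iu}$, and for a complex-valued $g$ let $g_S=\sum_{T\supseteq S}\hat g(T)\chi_{T\setminus S}$. We have the identity
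\[
\Tn_\rho(g\varphi)=\sum_{S\subseteq[n]}(1-\rho^2)^{|S|}\,(\Tn_\rho g_S)(\Tn_\rho\varphi_S).
\]
By bilinearity it suffices to check it for $g=\chi_A$ and $\varphi=\chi_B$. The right side is then $\chi_{A+B}$ times
$\sum_{S\subseteq A\cap B}(1-\rho^2)^{|S|}\rho^{|A|+|B|-2|S|}=\rho^{|A|+|B|-2|A\cap B|}=\rho^{|A+B|}$, as required.

Let $\alpha=2|u|\sqrt{E/n}$ and $\beta=2|u|\sqrt{n/E}$, so that $|1-\rho^2|\le\sqrt{\alpha\beta}$. Since $|\rho|=1$, the operator $\Tn_\rho$ preserves $L_2$ norms. Two applications of Cauchy--Schwarz give
\[
\E|\Tn_\rho(g\varphi)|\le\sum_S(\alpha\beta)^{|S|/2}\|g_S\|\|\varphi_S\|
\le\Big(\sum_S\alpha^{|S|}\|g_S\|^2\Big)^{1/2}\Big(\sum_S\beta^{|S|}\|\varphi_S\|^2\Big)^{1/2}.
\]
The first sum equals $\sum_T(1+\alpha)^{|T|}|\hat g(T)|^2\le e^{\alpha n}\|g\|^2$. Likewise the second is at most $e^{\beta E}\|\varphi\|^2$. As $\alpha n=\beta E=\lambda|u|$ and $|f|\le1$, we get
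$|\E[(\Tn_\rho f)\varphi g]|=|\E[f\,\Tn_\rho(g\varphi)]|\le e^{\lambda|u|}\|g\|\|\varphi\|$. This holds for every $g$, which proves \eqref{eq:complex}.

\paragraph{A cutoff with exponential decay.}
Let $J=\lceil\log\lambda\rceil\le2\log n$. For each $j\in[J]$ take $n_j=\lceil10\lambda2^{-j}\rceil$ random variables uniform on $\{-2^j,\dots,2^j\}$, all independent, and let $Y$ be the sum of all of them. Then $|Y|\le10\lambda J+2^{J+1}\le14\lambda J\le\Delta/2$.

For $0<|u|\le\pi$, the characteristic function of a variable at scale $j$ has modulus at most $1/(2^{j+1}|\sin(u/2)|)\le\pi/(2^{j+1}|u|)$. So if $\pi2^{-j}<|u|\le\pi2^{1-j}$, then $|\E e^{iuY}|\le2^{-n_j}\le e^{-\lambda|u|}$. For $|u|\le\pi2^{-J}$ we have $\lambda|u|\le\pi$. Therefore
\begin{equation}
\label{eq:decay}
|\E e^{iuY}|\le e^{\pi}e^{-\lambda|u|}\qquad\text{for all }|u|\le\pi.
\end{equation}

\paragraph{The truncation.}
Let $L=\lfloor3\Delta/2\rfloor$ and $\mu(j)=\Pr[|j+Y|\le L]$. Then $\mu(j)=1$ for $|j|\le\Delta$ and $\mu(j)=0$ for $|j|>2\Delta$. So $p=\sum_T\mu(|T|)\hat f(T)\chi_T$ satisfies the first two items. We have $\sum_j\mu(j)e^{-iju}=\mathrm{Dir}_L(u)\,\E e^{iuY}$, where $\mathrm{Dir}_L(u)=\sum_{|j|\le L}e^{iju}$ is the Dirichlet kernel. Fourier inversion gives
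\[
p=\frac1{2\pi}\int_{-\pi}^{\pi}\mathrm{Dir}_L(u)\,\E[e^{iuY}]\;\Tn_{e^{iu}}f\;du .
\]
The third item follows from \eqref{eq:complex}, \eqref{eq:decay} and the standard bound $\int_{-\pi}^\pi|\mathrm{Dir}_L|=O(\log L)$.
\end{proof}

\subsection{Lifting Squares through the Generator}

The next lemma follows the argument of \cite{Gri01,Sch08}.

\begin{lemma}
\label{lem:squares}
Let $G$ be $(w,k)$-expanding and let $6wE\le k$. For every $\varphi:\F_2^m\to\R$ of degree at most $E$ there are finitely many $\varphi_j:\F_2^n\to\R$ of degree at most $2wE$ such that, for all $g:\F_2^n\to\R$ of degree at most $k$,
\[
\E_z[g(Gz)\varphi(z)^2]=\sum_j\E_x[g(x)\varphi_j(x)^2].
\]
In particular, $\sum_j\|\varphi_j\|^2=\|\varphi\|^2$.
\end{lemma}

\begin{proof}
For $S,S'\subseteq[m]$ of size at most $E$, write $S\sim S'$ if $S+S'=\partial T$ for some $T$ with $|T|\le k$. By expansion, any such $T$ has $|T|\le2wE$. Since $4wE\le k$, the relation is transitive, and hence an equivalence relation. Choose a representative $S_j$ of the $j$-th class. For $S$ in this class choose $T_S$ with $\partial T_S=S+S_j$ and $|T_S|\le2wE$. Let $\varphi_j=\sum_{S\sim S_j}\hat\varphi(S)\chi_{T_S}$.

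It suffices to consider $g=\chi_T$ with $|T|\le k$. The left side is the sum of $\hat\varphi(S)\hat\varphi(S')$ over pairs with $S+S'=\partial T$. The right side is the same sum over pairs with $S\sim S'$ and $T_S+T_{S'}=T$. The second condition implies the first by applying $\partial$. Conversely, the first implies $S\sim S'$ and $|T|\le2wE$. Then $T+T_S+T_{S'}$ has size at most $6wE\le k$ and is mapped to $\emptyset$ by $\partial$, so it is empty.
\end{proof}

\subsection{From Squares to Smoothed Functions}

We first show that square roots of smoothed positive functions are close to low degree.

\begin{claim}
\label{clm:roots}
Let $t\in(0,1/2)$, and let $F_1,F_2:\F_2^m\to(0,\infty)$ satisfy $\max F_j/\min F_j\le e^{d_j}$. Then $\psi=\sqrt{\Noise_tF_1\cdot\Noise_tF_2}$ satisfies
$\|\psi-\psi^{\le E}\|^2\le\frac{d_1+d_2}{tE}\|\psi\|^2$.
\end{claim}

\begin{proof}
Write $z^{(i)}$ for $z$ with bit $i$ flipped. Fix $z$ and $F=F_j$. Let $\mu$ be the law of the noise vector $e$. Define the distribution $\nu(e)=\mu(e)F(z+e)/\Noise_tF(z)$, and let $\nu_i=\Pr_\nu[e_i=1]$. Then
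\[
\frac{\Noise_tF(z^{(i)})}{\Noise_tF(z)}=\E_{e\sim\nu}\frac{\mu(e^{(i)})}{\mu(e)}=\nu_i\frac{1-t}{t}+(1-\nu_i)\frac{t}{1-t}.
\]
This is an affine function of $\nu_i$ that equals $1$ at $\nu_i=t$ and has slope in $[0,1/t]$. So it is at least $1-(t-\nu_i)_+/t$.

Since $\mu$ is a product distribution, the relative entropy $\mathrm{KL}(\nu\|\mu)$ (in nats) is at least the sum of the relative entropies of the marginals. The $i$-th of these is at least $(t-\nu_i)_+^2/(2t)$. Also $\mathrm{KL}(\nu\|\mu)\le d_j$, because $\nu\le e^{d_j}\mu$. Hence
\[
\sum_i\Big(1-\frac{\Noise_tF_j(z^{(i)})}{\Noise_tF_j(z)}\Big)_+^2\le\frac{2d_j}{t}.
\]
For $\alpha,\beta>0$ we have $\sqrt{\alpha\beta}\ge\min\{\alpha,\beta\}$, and so $(1-\sqrt{\alpha\beta})_+^2\le(1-\alpha)_+^2+(1-\beta)_+^2$. It follows that $\sum_i(\psi(z)-\psi(z^{(i)}))_+^2\le\frac{2(d_1+d_2)}{t}\psi(z)^2$ for every $z$. Finally,
\[
E\cdot\|\psi-\psi^{\le E}\|^2\le\sum_S|S|\hat\psi(S)^2=\frac12\sum_i\E_z\big[(\psi(z)-\psi(z^{(i)}))_+^2\big]\le\frac{d_1+d_2}{t}\|\psi\|^2.\qedhere
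\]
\end{proof}

\begin{proposition}[Approximate positivity]
\label{prop:positivity}
Let $K,d\ge1$, $t\in(0,1/2)$, $\gamma\in(0,1/4]$ and $E\ge4d/(t\gamma^2)$. Suppose that $h:\F_2^m\to\R$ satisfies
\[
\E[h\varphi^2]\ge0\quad\text{and}\quad\|h\varphi\|\le K\|\varphi\|\qquad\text{for all real $\varphi$ of degree at most $E$.}
\]
Then for every $\omega:\F_2^m\to[0,1]$,
\[
\E[h\cdot\Noise_t\Noise_t\omega]\ \ge\ -8K\gamma\,\E[\omega]-6K^22^{-d}.
\]
\end{proposition}

\begin{proof}
Split $h=h_0+h_1$, where $h_1=h\cdot\one[|h|>2^d]$. Then $|h_1|\le2^{-d}h^2$. Define
\[
g=\Noise_th_0,\qquad P=\Noise_t(1+h_0^2),\qquad W=\Noise_t(\omega+2^{-d}).
\]
By Jensen's inequality, $g^2\le P-1$. Translating a function preserves its degree and its norm. Averaging the hypotheses over translates of $\varphi$ therefore gives, for every $\varphi$ of degree at most $E$,
\begin{equation}
\label{eq:three}
\E[g\varphi^2]\ge-2^{-d}K^2\|\varphi\|^2,\qquad\|g\varphi\|\le K\|\varphi\|,\qquad\E[P\varphi^2]\le2K^2\|\varphi\|^2.
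\end{equation}
Let $\psi=\sqrt W$ and $\xi=\sqrt{PW}$. Since $\ln(1+2^d)+\ln(1+4^d)\le4d$, Claim \ref{clm:roots} gives
$\|\psi-\psi^{\le E}\|\le\gamma\|\psi\|$ and $\|\xi-\xi^{\le E}\|\le\gamma\|\xi\|$.

\paragraph{The self-bounding step.}
Let $A=\{z:P(z)>32K^2\}$. The last inequality of \eqref{eq:three}, applied to $\xi^{\le E}$, gives $\|\one_A\,\xi^{\le E}\|\le\|\xi\|/4$. Hence $\|\one_A\,\xi\|\le(1/4+\gamma)\|\xi\|\le\|\xi\|/2$. At least three quarters of $\|\xi\|^2$ thus comes from outside $A$, where $\xi^2\le32K^2W$. This gives $\frac34\|\xi\|^2\le32K^2\|\psi\|^2$, and so
\[
\|g\psi\|\le\|\xi\|\le7K\|\psi\|.
\]

\paragraph{Replacing $W$ by a square.}
Let $\varphi=\psi^{\le E}$. Using \eqref{eq:three} and $\|\psi\|^2=\E[\omega]+2^{-d}\le2$,
\begin{align*}
\E[gW]&=\E[g\varphi^2]+\E[(g\psi+g\varphi)(\psi-\varphi)]\\
&\ge-(2^{-d}K^2+8K\gamma)\|\psi\|^2\ \ge\ -8K\gamma\,\E[\omega]-4K^22^{-d}.
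\end{align*}
Since $\Noise_t$ is self-adjoint, $\E[h\cdot\Noise_t\Noise_t\omega]=\E[gW]-2^{-d}\E[g]+\E[h_1\cdot\Noise_t\Noise_t\omega]$. The hypothesis for $\varphi=1$ gives $|\E[g]|\le K$ and $\E|h_1|\le2^{-d}K^2$, which completes the proof.
\end{proof}

\subsection{The Cheating Prover}
\label{sec:transfer-proof}

We now prove Theorem \ref{thm:transfer}.

\paragraph{Parameters.}
Let $t\in[\theta/2,\theta]$ satisfy $2t(1-t)=\theta$, so that $\Noise_\theta=\Noise_t\Noise_t$. Set
\begin{gather*}
K=K_0\log n,\qquad\gamma=\frac1{160K},\qquad d=c+\lceil\log n\rceil,\\
E=\Big\lceil\frac{4d}{t\gamma^2}\Big\rceil,\qquad E'=2w(E+wQ),\qquad\Delta=\Big\lfloor\frac k6\Big\rfloor.
\end{gather*}
By \eqref{eq:hyp} and $k\le n$, we have $E'=O(k^2/(Cn\log^2n))$ and $wd/t=O(k/C)$, with absolute implied constants. Also $k\ge\sqrt C$. So for large enough $C$,
\begin{equation}
\label{eq:params}
120\sqrt{nE'}\log n\le\Delta,\qquad Q\le2E'\le\Delta,\qquad4t\Delta/w\ge d.
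\end{equation}

\paragraph{The lifting map.}
For $\Omega:\F_2^m\to\R$, define $\Lift\Omega:\F_2^n\to\R$ by
\[
\Lift\Omega=\sum_{|T|\le\Delta}\widehat\Omega(\partial T)\,\chi_T .
\]
The map $\Lift$ is linear, and $\Lift1=1$ by expansion. For every $g:\F_2^n\to\R$,
\begin{equation}
\label{eq:lift}
\E_z[g(Gz)\Omega(z)]-\E_x[g\cdot\Lift\Omega]=\sum_{|T|>\Delta}\hat g(T)\,\widehat\Omega(\partial T).
\end{equation}

\begin{claim}[The negative mass is small]
\label{clm:negative}
Let $\omega:\F_2^m\to[0,1]$ and $\Omega=\Noise_\theta\omega$. Let $R:\F_2^n\to[0,1]$ depend only on a set $I$ of at most $Q$ coordinates. Then
\[
\E_x[R\cdot(\Lift\Omega)_-]\le\frac1{20}\E_z[R(Gz)\Omega(z)]+7K^22^{-d}.
\]
\end{claim}

\begin{proof}
Let $f=\one[\Lift\Omega<0]$. For $\alpha\in\F_2^I$, let $f_\alpha$ be $f$ with $x_I$ fixed to $\alpha$, viewed as a function on $\F_2^n$ that ignores $x_I$. Let $p_\alpha$ be its truncation from Lemma \ref{lem:truncation}, with parameters $E'$ and $\Delta$. Define
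\[
g(x)=\sum_\alpha R(\alpha)\,\one[x_I=\alpha]\,p_\alpha(x).
\]
Then $\deg g\le2\Delta+Q\le k/2$. Also $\|g\|\le K$, because each $p_\alpha$ ignores $x_I$ and has norm at most $K$.

Every character in $p_\alpha-f_\alpha$ has degree above $\Delta$ and is disjoint from $I$. So $g-Rf$ has no character of degree at most $\Delta$, and
\[
-\E[R\cdot(\Lift\Omega)_-]=\E[Rf\cdot\Lift\Omega]=\E[g\cdot\Lift\Omega].
\]
For $\Delta<|T|\le k/2$, the sets $\partial T$ are distinct, and $|\widehat\Omega(\partial T)|\le(1-2t)^{2\Delta/w}|\hat\omega(\partial T)|\le2^{-d}|\hat\omega(\partial T)|$ by \eqref{eq:params}. By Cauchy--Schwarz, the right side of \eqref{eq:lift} is at most $K2^{-d}$. It therefore suffices to prove
\begin{equation}
\label{eq:goal}
\E_z[g(Gz)\Omega(z)]\ge-\frac1{20}\E_z[R(Gz)\Omega(z)]-6K^22^{-d}.
\end{equation}

Let $J\subseteq[m]$ be the union of the supports of the rows in $I$, so $|J|\le wQ$. Fix $z_J=\beta$. This determines $\alpha=(Gz)_I$. Write $z=(\beta,z')$ and let $h(z')=p_\alpha(Gz)$. We check that $h$ satisfies the hypotheses of Proposition \ref{prop:positivity}.

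Let $\varphi(z')$ have degree at most $E$. The function $2^{|J|/2}\one[z_J=\beta]\varphi(z')$ has degree at most $E+wQ$ and the same norm as $\varphi$. Since $3E'\le k$, Lemma \ref{lem:squares} applies to it, and gives functions $\varphi_j$ of degree at most $E'$. Both $p_\alpha$ and $p_\alpha^2$ have degree at most $4\Delta\le k$, and each $\varphi_j^2$ has degree at most $\Delta$. Hence
\[
\E[h\varphi^2]=\sum_j\E[p_\alpha\varphi_j^2]=\sum_j\E[f_\alpha\varphi_j^2]\ge0,
\qquad
\|h\varphi\|^2=\sum_j\|p_\alpha\varphi_j\|^2\le K^2\|\varphi\|^2 .
\]
The noise acts independently on $z_J$ and on $z'$, so $\Omega(\beta,\cdot)=\Noise_t\Noise_t\omega_\beta$ for some $\omega_\beta$ with values in $[0,1]$. Proposition \ref{prop:positivity} now gives
$\E_{z'}[h\cdot\Omega(\beta,\cdot)]\ge-\frac1{20}\E_{z'}[\Omega(\beta,\cdot)]-6K^22^{-d}$.
Multiplying by $R(\alpha)$ and averaging over $\beta$ proves \eqref{eq:goal}.
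\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $(\omega_v(y))_v$ be the strategy of $\Prv_y$, and let $\Omega_v=\Noise_\theta\omega_v$. The string $z$ is uniform, and given $z$, the string $y$ is a $\theta$-noisy copy of it. So the experiment in the theorem reaches leaf $\ell$ with probability
$\pi_\ell=\E_z[R_\ell(Gz)\Omega_\ell(z)]$.

Define $S_v=\Lift\Omega_v$. Since $\Lift\Noise_\theta$ is linear and maps $1$ to $1$, the numbers $(S_v(x))_v$ form a signed strategy for every $x$. By conditioning on the verifier's coins, each $R_\ell$ is a convex combination of $\{0,1\}$-valued functions of at most $Q$ coordinates. As $Q\le\Delta$, Equation \eqref{eq:lift} gives $\E_x[S_\ell R_\ell]=\pi_\ell$. Claim \ref{clm:negative} gives $\E_x[(S_\ell)_-R_\ell]\le\pi_\ell/20+7K^22^{-d}$. We apply Lemma \ref{lem:rounding} for each $x$ and average:
\[
\E_x[\val(x)]\ge\sum_{\ell\text{ accepting}}\pi_\ell-\frac1{20}\sum_\ell\pi_\ell-2^{c+1}\cdot7K^22^{-d}
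\ge\sum_{\ell\text{ accepting}}\pi_\ell-\frac1{20}-\frac{14K^2}{n}.
\]
The last term is at most $1/20$ when $C$ is large enough.
\end{proof}

\section{The Lower Bound for Distribution Properties}
\label{sec:lower}

Fix $\eta\in(0,1/4)$ and let $r=\lceil13/\eta\rceil$. Given $N$, let $q=2^b$ be the largest power of two with $q^{r+1}+2\le N$, and let $M=q^r$. We assume that $N$ is large in terms of $r$. (For the finitely many $N$ that do not allow $q\ge8$, let $\Pi_N$ contain all distributions.) We identify $q^{r+1}+2$ elements of $[N]$ with $(\F_q^r\times\F_q)\cup\{\bot_0,\bot_1\}$.

A \emph{string} $x$ assigns a symbol $x_p\in\F_q$ to each point $p\in\F_q^r$. Fixing a basis of $\F_q$ over $\F_2$, we also view it as an element of $\F_2^n$, where $n=bM$.

\subsection{The Hard Property}

For a string $x$, let $H(x)$ be the matrix over $\F_q$ with rows and columns indexed by $\{0,\dots,q/4-1\}^r$ and with entries
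\[
H(x)_{u,v}=\sum_{p\in\F_q^r}x_p\,p^{u+v},\qquad\text{where }p^u=\prod_jp_j^{u_j}\text{ and }0^0=1 .
\]
It has $M/4^r$ rows. Changing one symbol of $x$ adds a matrix of rank one, and so changes the rank by at most one.

\begin{construction}[The property $\Pi$]
\label{con:property}
For a distribution $D$ over $[N]$ and a threshold $\zeta>0$, let $x^\zeta(D)$ be the string whose symbol at $p$ is the sum, in $\F_q$, of all $\sigma$ with $D(p,\sigma)>\zeta$. Define
\[
\Phi(D)=\int_{1/(2qM)}^{1}\rank H\big(x^\zeta(D)\big)\,d\zeta,\qquad
\Psi(D)=D(\bot_0)-D(\bot_1)+\frac{\Phi(D)-1}{2},
\]
and let $\Pi_N=\{D:\Psi(D)\le0\}$.
\end{construction}

The two extra elements serve only to give the distance a closed form.

\begin{claim}
\label{clm:distance}
For every $D$ we have $\TV(D,\Pi_N)=\Psi(D)_+/2$. This value is computable in uniform $\NC$.
\end{claim}

\begin{proof}
The strings $x^\zeta(D)$ and $x^\zeta(D')$ can differ at $p$ only if $\zeta$ lies between $D(p,\sigma)$ and $D'(p,\sigma)$ for some $\sigma$. Integrating over $\zeta$ gives $|\Phi(D)-\Phi(D')|\le\sum_{p,\sigma}|D(p,\sigma)-D'(p,\sigma)|$. Hence $|\Psi(D)-\Psi(D')|\le2\TV(D,D')$, and the distance to $\Pi_N$ is at least $\Psi(D)/2$.

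Taking $D'$ to be the point mass on $\bot_0$ shows that $\Phi(D)\le1$, and so $\Psi(D)\le D(\bot_0)$. If $\Psi(D)>0$, we can therefore move mass $\Psi(D)/2$ from $\bot_0$ to $\bot_1$, which gives a distribution in $\Pi_N$.

The integrand in $\Phi$ is a step function with at most $N$ breakpoints. We sort the breakpoints, compute the ranks in parallel, and take the weighted sum. The field has polynomial size, and matrix rank is computable in uniform $\NC$ \cite{Mul87}.
\end{proof}

\paragraph{The hard distributions.}
For a string $x$ and a \emph{bias} $a\in(0,1/2]$, define $D_x^a$ by
\[
D^a_x(\bot_0)=\frac12,\qquad D^a_x(p,\sigma)=\frac1{2M}\Big(\frac{1-a}{q}+a\cdot\one[\sigma=x_p]\Big).
\]
In the range of integration, $x^\zeta(D_x^a)$ equals $x$ on an interval of length $a(1-1/q)/(2M)$ and is zero elsewhere. By Claim \ref{clm:distance},
\begin{equation}
\label{eq:dist}
\TV(D^a_x,\Pi_N)=\frac{a(1-1/q)}{8M}\cdot\rank H(x).
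\end{equation}

\begin{claim}
\label{clm:far}
For a uniformly random string $x$, with probability at least $1-1/(q-1)$ the matrix $H(x)$ is nonsingular, and hence $\TV(D^a_x,\Pi_N)\ge a/(16\cdot4^r)$.
\end{claim}

\begin{proof}
View a nonzero column vector $g$ as a polynomial with individual degrees below $q/4$. The $u$-th entry of $H(x)g$ is $\sum_px_p\,g(p)p^u$. The functions $p\mapsto g(p)p^u$ are linearly independent, since any nontrivial combination of them is a nonzero polynomial with individual degrees below $q$. So $H(x)g$ is uniformly distributed, and vanishes with probability $q^{-M/4^r}$. Take a union bound over the $(q^{M/4^r}-1)/(q-1)$ choices of $g$ up to scaling.
\end{proof}

\subsection{The Code}

Below, a \emph{line} is an axis-parallel line in $\F_q^r$.

\begin{construction}[The generator $G$]
\label{con:generator}
The matrix $G\in\F_2^{n\times m}$ has one column for each axis $j\in[r]$, line parallel to that axis, pair $\alpha,\beta\in\F_q$, and exponent $0\le l<q/4$. This column is the string that equals $\alpha(p_j-\beta)^l$ at the points $p$ of the line and is zero elsewhere. Repeated columns are kept.
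\end{construction}

\begin{claim}
\label{clm:code}
We have $H(Gz)=0$ for every $z\in\F_2^m$. The matrix $G$ is $(w,k)$-expanding for $w=rq^3$ and $k=(q/8)^r$.
\end{claim}

\begin{proof}
If $x$ is a column of $G$, then each entry of $H(x)$ is the sum over $\F_q$ of a univariate polynomial of degree at most $3q/4-3<q-1$. Such sums vanish. Since $H$ is additive, $H(Gz)=0$ for all $z$.

A point lies on $r$ lines, each with $q^3/4$ columns, so every row has at most $w/4$ ones. Now let $0<|T|\le k$, and let $X\subseteq\F_q^r$ be the set of points that have a bit in $T$. Then $|T|/b\le|X|\le k$. Call a line \emph{thin} if it contains between $1$ and $q/4$ points of $X$. The columns of a line span, over $\F_2$, all polynomials of degree below $q/4$ on it. On a thin line these polynomials take arbitrary values at the points of $X$. So some column of that line has odd inner product with $T$, and $|\partial T|$ is at least the number of thin lines.

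Let $p$ be uniform in $X$, and let $\delta$ be the probability that it lies on a thin line. Write $p_{-j}$ for its coordinates other than the $j$-th. Given $p_{-j}$, the point $p$ is uniform among the points of $X$ on the corresponding line, so the Shannon entropy satisfies $\mathbb H(p_j\mid p_{-j})\ge(1-\delta)(b-2)$. By the chain rule,
\[
r(1-\delta)(b-2)\le\sum_j\mathbb H(p_j\mid p_{-j})\le\mathbb H(p)\le r(b-3).
\]
Thus $\delta\ge1/b$. The number of thin lines is therefore at least $|X|/(bq)\ge|T|/(b^2q)\ge|T|/w$.
\end{proof}

By \eqref{eq:dist}, we have $D^a_{Gz}\in\Pi_N$ for every $z$ and every bias $a$. The last ingredient says that noise on $z$ is indistinguishable from a small decrease in the bias. It is proved in Appendix \ref{app:noise}.

\begin{lemma}[The noise is invisible]
\label{lem:invisible}
Let $a\in(0,1/2]$, $s\ge1$ and $\theta>0$ satisfy
\[
2a^2q^2s\le M\qquad\text{and}\qquad w\theta\le\min\Big\{\frac14,\ \frac{\sqrt M}{30a^2q^2s}\Big\}.
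\]
Let $e\in\F_2^m$ have independent bits, each equal to $1$ with probability $\theta$. There is $a'\in(0,a]$ such that for every string $x$,
\[
\TV\Big(\E_e\big[(D^a_{x+Ge})^{\otimes s}\big],\ (D^{a'}_x)^{\otimes s}\Big)\le\frac1{20}.
\]
\end{lemma}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Pi$ from Construction \ref{con:property} and $\eps_0=1/(32\cdot4^r)$. The first item is Claim \ref{clm:distance}. For the second, let $\eps\le\eps_0$, and let $\V$ be a verifier that satisfies completeness, with
\[
1\le s\le N^{1-\eta}/\eps,\qquad c\le N^{1-\eta}\min\{1,\sqrt N/(\eps^2s)\}.
\]
We show that $\V$ is not sound. All requirements below that $q$ be large depend only on $r$.

\paragraph{Parameters.}
Let $a=16\cdot4^r\eps\le1/2$ and $B=\max\{1,a^2s/\sqrt M\}$. For large $q$ we have $a\le\sqrt q\,\eps$ and $qM\le N\le q^2M$. In particular $N^\eta\ge q^{13}$, $N^{1-\eta}\le M/q^{11}$, and $B\le q^2\max\{1,\eps^2s/\sqrt N\}$. Therefore
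\[
as\le M/q^9,\qquad cB\le M/q^9,\qquad B\log n\le\sqrt M\log n\le M/q^9 ,
\]
where the last step uses $r\ge52$. Set $\theta=\frac1w\min\{\frac14,\frac{\sqrt M}{30a^2q^2s}\}$ and $Q=b\lfloor10as\rfloor$. Then Lemma \ref{lem:invisible} applies. Moreover $1/\theta\le30q^2wB$, and so
\[
\frac{w(c+\log n)}{\theta}+w^2Q\le\frac{60r^2M}{q}+\frac{10r^2bM}{q^3}.
\]
On the other hand $k^2/n=M/(64^rb)$ and $\log n\le(r+1)b$. Since $b=\log q$, condition \eqref{eq:hyp} holds for large $q$.

\paragraph{From samples to queries.}
A sample from $D^a_x$ can be drawn as follows. With probability $1/2$ output $\bot_0$. With probability $(1-a)/2$ output a uniform pair $(p,\sigma)$. With probability $a/2$ choose a uniform $p$, read $x_p$, and output $(p,x_p)$. Let $\V'$ generate $s$ samples in this way and run $\V$ on them, except that it rejects without reading anything if more than $10as$ symbols would have to be read. By Markov's inequality this happens with probability at most $1/20$. Then $\V'$ is a $Q$-query verifier with communication complexity $c$.

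\paragraph{A noisy prover succeeds.}
Let $a'$ be as in Lemma \ref{lem:invisible}. For each $y\in\F_2^m$ we have $D^{a'}_{Gy}\in\Pi_N$. So there is a strategy $\Prv_y$ that $\V$ accepts with probability at least $2/3$ on samples from $D^{a'}_{Gy}$. Let $z=y+e$. By Lemma \ref{lem:invisible}, drawing the samples from $D^a_{Gz}$ instead changes this probability by at most $1/20$. Hence $\V'$ with input $Gz$ accepts $\Prv_y$ with probability at least $2/3-1/10$.

\paragraph{A cheating prover succeeds.}
By Claim \ref{clm:code} and Theorem \ref{thm:transfer}, the verifier $\V'$ has $\E_x[\val(x)]\ge2/3-1/5>0.46$. By Claim \ref{clm:far}, for large $q$ there is a string $x$ with $\TV(D^a_x,\Pi_N)\ge\eps$ and $\val(x)\ge0.45$. Any strategy is accepted by $\V$ on $D^a_x$ at least as often as by $\V'$ on $x$. So $\V$ accepts an $\eps$-far distribution with probability at least $0.45$, and is not sound.\footnote{For $\eps\ge N^{-1/2}$ the theorem also holds if probabilities are restricted to precision $1/\poly(N)$, as in \cite{HR25a}. Rounding $a$ and $a'$ up to multiples of $M^{-3}$ preserves membership and farness by \eqref{eq:dist}, and changes the law of the $s\le N^{3/2}$ samples by $o(1)$.}
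\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:np}]
The parameters in the corollary satisfy the two bounds assumed in the proof above, which used only completeness. So for every large $N$ there is an $\eps_0$-far distribution $D^{1/2}_x$ on which some strategy is accepted with probability at least $0.45$. This distribution can be sampled exactly by a circuit of size $\poly(N)$.

Suppose that $\NP\subseteq\Ppoly$, and let $F(u,v)\ge0$ be computed by a polynomial-size circuit. Then polynomial-size circuits can, given $u$, find a $v$ that maximizes $F(u,v)$. By approximate counting with an $\NP$ oracle \cite{Sto83}, they can also compute $\sum_vF(u,v)$ within a factor of $1\pm1/N$. At a leaf of the protocol tree, $U_\ell$ is such a sum, over the coins of the verifier and of the sampler. Moving up the tree by one whole message takes one more sum or maximum. There are $O(1)$ messages, so at all message boundaries $U_v$ is approximated within a factor of $1\pm O(1/N)$ by polynomial-size circuits. The prover that always sends a message maximizing this approximation has polynomial size. It is accepted with probability at least $0.45-O(1/N)>1/3$, which contradicts computational soundness.
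\end{proof}

\begin{thebibliography}{BHKKMP16}

\bibitem[BBCS25]{BBCS25} A. Biswas, M. Bun, C. Canonne and S. Sivakumar. Interactive proofs for distribution testing with conditional oracles. ECCC TR25-198, 2025.

\bibitem[BHK$^+$16]{BHKKMP16} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.

\bibitem[CG18]{CG18} A. Chiesa and T. Gur. Proofs of proximity for distribution testing. ITCS 2018.

\bibitem[CPS$^+$26]{CPSTY26} C. Canonne, S. Polgar, A. V. Singh, A. Thyagarajan and Q. Yang. Verification of statistical properties: redefining the possible. arXiv:2611.26951, 2026.

\bibitem[DDTZ26]{DDTZ26} E. Du, C. Dwork, P. Tankala and L. Zhang. Differentially private verification of distribution properties. arXiv:2604.10819, 2026.

\bibitem[EI20]{EI20} A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the Hamming cube. \emph{Probability Theory and Related Fields} 178, 2020.

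\bibitem[Gri01]{Gri01} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science} 259, 2001.

\bibitem[Her24]{Her24} T. Herman. Public coin interactive proofs for label-invariant distribution properties. RANDOM 2024.

\bibitem[HKK$^+$26]{HKKLMT26} J.-T. Hsieh, D. Kane, P. Kothari, J. Li, S. Mohanty and S. Tiegel. Rigorous implications of the low-degree heuristic. arXiv:2601.05850, 2026.

\bibitem[HLV18]{HLV18} E. Haramaty, C. H. Lee and E. Viola. Bounded independence plus noise fools products. \emph{SIAM Journal on Computing} 47, 2018.

\bibitem[HR22]{HR22} T. Herman and G. N. Rothblum. Verifying the unseen: interactive proofs for label-invariant distribution properties. STOC 2022.

\bibitem[HR23]{HR23} T. Herman and G. N. Rothblum. Doubly-efficient interactive proofs for distribution properties. FOCS 2023.

\bibitem[HR24]{HR24} T. Herman and G. N. Rothblum. Interactive proofs for general distribution properties. FOCS 2024. ECCC TR24-094.

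\bibitem[HR25a]{HR25a} T. Herman and G. N. Rothblum. How to verify any (reasonable) distribution property: computationally sound argument systems for distributions. ICLR 2025. Preprint on arXiv, September 2024.

\bibitem[HR25b]{HR25b} T. Herman and G. N. Rothblum. Proving natural distribution properties is harder than testing them. ECCC TR25-152, 2025.

\bibitem[IMR14]{IMR14} R. Impagliazzo, C. Moore and A. Russell. An entropic proof of Chang's inequality. \emph{SIAM Journal on Discrete Mathematics} 28, 2014.

\bibitem[Ing34]{Ing34} A. E. Ingham. A note on Fourier transforms. \emph{Journal of the London Mathematical Society} 9, 1934.

\bibitem[KMvS96]{KMvS96} D. Koller, N. Megiddo and B. von Stengel. Efficient computation of equilibria for extensive two-person games. \emph{Games and Economic Behavior} 14, 1996.

\bibitem[KR15]{KR15} Y. T. Kalai and R. D. Rothblum. Arguments of proximity. CRYPTO 2015.

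\bibitem[Mul87]{Mul87} K. Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an arbitrary field. \emph{Combinatorica} 7, 1987.

\bibitem[Pan08]{Pan08} L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Transactions on Information Theory} 54, 2008.

\bibitem[Pet60]{Pet60} W. W. Peterson. Encoding and error-correction procedures for the Bose--Chaudhuri codes. \emph{IRE Transactions on Information Theory} 6, 1960.

\bibitem[RVW13]{RVW13} G. N. Rothblum, S. Vadhan and A. Wigderson. Interactive proofs of proximity: delegating computation in sublinear time. STOC 2013.

\bibitem[Sch08]{Sch08} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.

\bibitem[Sto83]{Sto83} L. Stockmeyer. The complexity of approximate counting. STOC 1983.

\end{thebibliography}

\appendix

\section{The Noise Is Invisible}
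\label{app:noise}

We prove Lemma \ref{lem:invisible}.

\paragraph{A single sample.}
Fix a point $p$, and consider the values at $p$ of the $w/4$ columns whose line passes through $p$. Because $\beta$ ranges over $\F_q$ in Construction \ref{con:generator}, this multiset does not depend on $p$. Because $\alpha$ does, it is invariant under multiplication by nonzero scalars. So $(Ge)_p$ has the same law for all $p$, and this law is uniform on the nonzero symbols. Also $\Pr[(Ge)_p\ne0]\le w\theta/4$. Hence, for some $\tau\in[0,w\theta]$, the symbol $(Ge)_p$ is zero with probability $1-\tau$ and uniform in $\F_q$ with the remaining probability. With $a'=(1-\tau)a$, it follows that
\[
\E_e\big[D^a_{x+Ge}\big]=D^{a'}_x .
\]

\paragraph{The second moment.}
Write $D_e=D^a_{x+Ge}$ and $\bar D=D^{a'}_x$, and let $e'$ be an independent copy of $e$. The $\chi^2$-divergence of $\E_e[D_e^{\otimes s}]$ from $\bar D^{\otimes s}$ satisfies
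\[
1+\chi^2=\E_{e,e'}\Big[\Big(\sum_{u:\bar D(u)>0}\frac{D_e(u)D_{e'}(u)}{\bar D(u)}\Big)^s\Big]
=\E\Big[\Big(1+\sum_pZ_p\Big)^s\Big]\le\E\exp\Big(s\sum_pZ_p\Big),
\]
where
\[
Z_p=\sum_\sigma\frac{(D_e-\bar D)(p,\sigma)\cdot(D_{e'}-\bar D)(p,\sigma)}{\bar D(p,\sigma)} .
\]
Let $\nu_p\in\R^{\F_q}$ be the indicator vector of the symbol $(x+Ge)_p$ minus its expectation, and define $\nu'_p$ in the same way from $e'$. In the Euclidean norm, $|\nu_p|^2\le2$ and $\E|\nu_p|^2\le1-(1-\tau)^2\le2\tau$. We have $(D_e-\bar D)(p,\cdot)=\frac a{2M}\nu_p$ and $\bar D(p,\sigma)\ge1/(4qM)$, so $|Z_p|\le\frac{a^2q}{M}|\nu_p||\nu_p'|$. Therefore
\[
\E[Z_p]=0,\qquad|Z_p|\le\frac{2a^2q}{M},\qquad\E[Z_p^2]\le\frac{4a^4q^2\tau^2}{M^2}.
\]

\paragraph{Splitting into independent classes.}
Partition the points into $q$ classes according to the value of $p_1+\dots+p_r$. Two points of the same class never share a line, so their variables $Z_p$ depend on disjoint sets of bits of $(e,e')$. The variables within a class are thus mutually independent. By hypothesis $|qsZ_p|\le1$, and $\exp(y)\le1+y+y^2$ for $|y|\le1$. H\"older's inequality over the $q$ classes gives
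\[
1+\chi^2\le\prod_p\big(\E\exp(qsZ_p)\big)^{1/q}\le\exp\Big(qs^2\sum_p\E[Z_p^2]\Big)\le\exp\Big(\frac{4a^4q^3\tau^2s^2}{M}\Big)\le\exp\Big(\frac4{900}\Big).
\]
So $\chi^2\le1/100$, and the total variation distance is at most $\frac12\sqrt{\chi^2}\le1/20$. \qed

\end{document}
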